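\documentclass[11pt]{article}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amsthm,amssymb,natbib}
\newtheorem{prop}{Proposition}
\newtheorem{cor}{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{definition}{Definition}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Corner Repair and Loss of Memory in\\ Biased Majority Voting}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study the synchronous nearest-neighbor majority rule on the square lattice, with errors of probability $p$ in one direction and $q$ in the other. For every fixed ratio $q/p\neq1$ and all sufficiently small noise, the automaton has a unique stationary law and converges to it exponentially fast from every initial state. The same holds whenever $m=\min(p,q)$ is small and $|p-q|>m^{11/10}$. This confirms, in the low-noise limit, the prediction that symmetric majority voting cannot store a bit under biased noise, in contrast to Toom's rule. The proof shows that a large droplet of the favored state keeps repairing its corners during the long waits between the rare errors that make it grow.
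\end{abstract}

\section{Introduction}

Local majority voting is the simplest way to protect a stored bit. A copy of the bit is placed at every site of a lattice, and each site repeatedly adopts the majority value in its neighborhood. Isolated errors disappear in one step. Whether the bit survives forever depends on the shape of the neighborhood. If a site consults itself and its northern and eastern neighbors, the theorem of \citet{toom} gives two stationary laws for all small error probabilities, however unequal they are.

The natural neighborhood, a site and all four of its neighbors, is expected to behave differently. In the droplet picture of \citet{bg}, a rule resists bias because its flat interfaces move in a way that shrinks every droplet. A symmetric rule has no such motion, so any bias should make large droplets of the favored state grow. Turning this picture into a proof is not immediate. Every rectangle with sides at least two is a fixed point of the noiseless rule, so all the motion comes from the errors. One error removes a corner, whereas two simultaneous errors are needed to start a new row. Why should a droplet last long enough to grow, when its corners are attacked so much more often and the two error probabilities are nearly equal?

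We prove that it does, and deduce ergodicity for every fixed nonzero bias at low noise. The bias may also tend to zero with the noise. If $p$ and $q$ are the two error probabilities and $m=\min(p,q)$ is small, it suffices that $|p-q|>m^{11/10}$. Near the origin of the $(p,q)$-plane, several stationary laws can therefore exist only in a cusp tangent to the diagonal. The full prediction, ergodicity for all $p\neq q$, is stronger, and we do not prove it.

The argument has three steps. We first describe the damage at one corner by a Markov chain on Young diagrams, for which an exponentially weighted area satisfies an exact linear recursion. We next show that a large droplet recovers from a pair of unfavorable errors with overwhelming probability, and that a pair of favorable errors sometimes gives it a new row. We then use a block construction to show that the favored state cuts every long path along which the initial condition could be remembered.

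\medskip

Three lines of earlier work are relevant. The first concerns noisy voting, which goes back to \citet{vpp}. Ergodicity at high noise follows from general criteria; see \citet{lms}. In one dimension, \citet{gray82,gray87} proves ergodicity for nearest-neighbor monotone systems. At low noise, \citet{toom} and \citet{ponselet} treat rules that erase finite islands without help from the noise, which the symmetric rule does not do. \citet{mst} prove ergodicity under arbitrarily small noise for several families of automata that do not include it. For the rule studied here, \citet{bbjw} analyze unbiased noise on a torus of fixed size as the noise vanishes. We know of no earlier proof of low-noise ergodicity on $\Z^2$ for any fixed ratio $q/p\in(0,1)$.

The second concerns nucleation and growth. \citet{ds} analyze the row-by-row growth of droplets in the low-temperature Ising model, and \citet{chen} studies the stability of a nonreversible population model under spontaneous births. Our droplets grow in the same geometric way. In those models, the dynamics favors one state at a corner even without the small perturbation. Here the unperturbed rule favors neither state, and no formula for a stationary law is available.

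The third supplies our tools. The weighted area is a form of the exponential transform of \citet{gartner} for asymmetric exclusion, and \citet{gpr} use such weights to study biased lattice paths. Proving uniqueness by excluding long paths of unoccupied blocks follows \citet{durrett}. The only outside result used in the proofs, beyond textbook probability, is the bound on cutsets of \citet{bb}.

Section \ref{sec:model} defines the automaton, and Section \ref{sec:main} states the main result. Section \ref{sec:droplets} constructs growing droplets. Section \ref{sec:robust} treats variable error probabilities and finite tori, and Section \ref{sec:conclusion} lists what remains open. Proofs are in the appendix.

\section{Model}\label{sec:model}

\subsection{Sites, Votes, and Errors}

Each site of $\Z^2$ is in state $0$ or $1$, and we identify a configuration with its set of ones. Write $|x|=|x_1|+|x_2|$; distances between sites refer to this norm. Let $B_n=[-n,n]^2\cap\Z^2$ and $N(x)=\{y:|y-x|\le1\}$. The majority map is
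\[
M(A)=\{x:\ \#(A\cap N(x))\ge3\}.
\]

Fix $p,q\ge0$ with $p+q\le1$. Independently for each site and time $t\ge1$, the site belongs to $P_t$ with probability $p$, to $Q_t$ with probability $q$, and otherwise to neither set. The automaton evolves by
\begin{equation}\label{eq:dyn}
\xi_t=\big(M(\xi_{t-1})\cup P_t\big)\setminus Q_t .
\end{equation}
Thus a vote for $0$ is overturned with probability $p$, and a vote for $1$ with probability $q$.

\subsection{Extremal Trajectories}

We run all initial configurations with the same errors. Let $\underline\xi$ and $\overline\xi$ start from $\emptyset$ and $\Z^2$. Since \eqref{eq:dyn} preserves inclusion, every trajectory satisfies $\underline\xi_t\subseteq\xi_t\subseteq\overline\xi_t$. We write
\[
A_t=M(\underline\xi_{t-1}),\qquad t\ge1,
\]
for the set of sites that vote for $1$ in the lowest trajectory. At time $t$, all trajectories agree on $A_t$.

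\subsection{Ergodicity}

\begin{definition}
The automaton is \emph{exponentially ergodic} if it has a unique stationary law $\mu$ and there are $C_1,c_1>0$ with the following property. For every initial configuration and finite $V\subset\Z^2$, the law of $\xi_t\cap V$ is within $C_1(\#V)e^{-c_1t}$ of the corresponding marginal of $\mu$ in total variation.
\end{definition}

A stationary law exists by compactness. By coupling with a stationary trajectory, exponential ergodicity follows from
\begin{equation}\label{eq:couple}
\P\big(x\in\overline\xi_t\setminus\underline\xi_t\big)\le C_1e^{-c_1t}\qquad\text{for all }x\text{ and }t.
\end{equation}

\subsection{Discussion of Assumptions}

\paragraph{The neighborhood.} A site takes part in its own vote. When its four neighbors are evenly split, it keeps its state unless an error occurs. This is why staircase boundaries are frozen without noise.

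\paragraph{Synchronous updating.} A single error near a staircase changes only corners in its neighborhood, and the next vote produces another staircase. To first order, every corner of a given type then flips with the same probability. The recursion in Lemma \ref{lem:corner} relies on this fact.

\section{Ergodicity and Phase Selection}\label{sec:main}

\subsection{The Main Result}

\begin{prop}[Ergodicity under bias]\label{prop:main}
There are absolute constants $\eps_0,c,C>0$ such that the following holds. Suppose that $p+q\le1$ and that $m=\min(p,q)$ satisfies
\begin{equation}\label{eq:bias}
m<\eps_0\qquad\text{and}\qquad|p-q|>m^{11/10}.
\end{equation}
Then \eqref{eq:couple} holds with constants depending on $p$ and $q$, and the automaton is exponentially ergodic. Under its stationary law, a given site is in the favored state ($1$ if $p>q$, and $0$ if $q>p$) with probability at least $1-Cm^c$.
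\end{prop}

\begin{cor}\label{cor:ray}
For every $r\in[0,1)$ there is $p_r>0$ such that the automaton is exponentially ergodic whenever $0<p<p_r$ and $q\le rp$. As $p\to0$ in this region, the stationary law converges weakly to the point mass on the all-one configuration.
\end{cor}

The stationary density of ones therefore changes from nearly $0$ to nearly $1$ as the parameters cross the cusp left out by \eqref{eq:bias}.

\subsection{Reduction to a Reference Noise}

Exchanging the two states, we may assume $p>q$. We compare the automaton with one that has a single small parameter $\eps$. Set
\[
h=\eps^{1/10},\qquad\lambda=\log(1/\eps),\qquad\bar p=\eps(1+h).
\]
From now on, $\eps$ is smaller than a suitable absolute constant $\eps_0$. The letters $c$ and $C$ denote positive absolute constants that may change between occurrences.

Let $(\bar P_t,\bar Q_t)_{t\in\Z}$ be error sets with probabilities $\bar p$ and $\eps$. We call their elements \emph{reference errors} and define the increasing maps
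\[
F_t(A)=M\big((A\cup\bar P_t)\setminus\bar Q_t\big).
\]

\begin{lem}\label{lem:reference}
Suppose that $q<\eps$ and $\bar p<p$. There are $\eta>0$ and a coupling in which
\begin{equation}\label{eq:reference}
A_{t+1}\supseteq F_t(A_t)\cup M(S_t),\qquad t\ge1.
\end{equation}
Here each site belongs to $S_t$ with probability $\eta$, independently over sites and times and independently of the reference errors.
\end{lem}

The sets $S_t$ will create droplets, at an extremely small rate. The maps $F_t$ will make them grow.

\section{Growing Droplets}\label{sec:droplets}

\subsection{A Single Corner}

Let $\N=\{0,1,\dots\}$. A \emph{diagram} is a finite set $Y\subset\N^2$ that is closed downward in the coordinatewise order. It represents the sites missing from the corner of a quadrant of ones. A cell $x\in\N^2\setminus Y$ is \emph{addable} if $Y\cup\{x\}$ is a diagram. A cell $y\in Y$ is \emph{removable} if $Y\setminus\{y\}$ is a diagram. We write $\Delta_a=\{x\in\N^2:|x|<a\}$.

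The \emph{corner chain} passes from $Y_t$ to $Y_{t+1}$ by making the following changes simultaneously.
\begin{enumerate}
\item Add each addable $x$ for which $\bar Q_t$ meets $\{x,x+e_1,x+e_2\}$.
\item Remove each removable $y$ for which $\bar P_t$ meets $\{y,y-e_1,y-e_2\}$ and $\bar Q_t$ has no site within distance $2$ of $y$.
\end{enumerate}
The last condition prevents $y$ from being removed while $y+e_i$ is added, so $Y_{t+1}$ is a diagram. An addable cell is added with probability $\beta$, and a removable cell is removed with probability $\alpha$, where
\[
\beta=1-(1-\eps)^3,\qquad\alpha=(1-\eps)^{10}\big[(1-\eps)^3-(1-\eps-\bar p)^3\big].
\]
Define
\[
\theta=\sqrt{\alpha/\beta}=1+\tfrac h2+O(h^2),\qquad\gamma=\beta(\theta-1)^2,\qquad\Phi(Y)=\sum_{x\in Y}\theta^{|x|}.
\]
The length and time scales of repair are
\begin{equation}\label{eq:scales}
K=\Big\lceil\frac{10\lambda}{\log\theta}\Big\rceil\asymp\frac\lambda h,\qquad
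\tau=\Big\lceil\frac{100K\log\theta}{\gamma}\Big\rceil\asymp\frac{\lambda}{\eps h^2}.
\end{equation}
In particular, $\theta^{-K}\le\eps^{10}$ and $\tau\le\eps^{-3}$.

\begin{lem}[Corner repair]\label{lem:corner}
The corner chain satisfies
\begin{equation}\label{eq:drift}
\E[\Phi(Y_{t+1})\mid Y_t]=(1-\gamma)\Phi(Y_t)+\beta.
\end{equation}
If $Y_0\subseteq\Delta_a$ for a positive integer $a\le100K$, then with probability at least $1-C\eps^6$,
\begin{equation}\label{eq:repair}
Y_t\subseteq\Delta_{a+K}\ \text{ for all }t\le\eps^{-3},\qquad\text{and}\qquad Y_\tau\subseteq\Delta_K.
\end{equation}
\end{lem}

Damage thus stays confined for $\eps^{-3}$ steps. This is much longer than the wait, of order at most $\eps^{-2}$, for two adjacent errors.

\subsection{Rectangles with Damaged Corners}

Let $R$ be a lattice rectangle. Place a diagram at each of its four corners, using coordinates that point into $R$. The \emph{droplet} $W$ is $R$ minus the four diagrams. It is \emph{admissible} if it contains two adjacent full rows and two adjacent full columns of $R$. Running the four corner chains with the reference errors, each in its own coordinates, gives droplets $W_t$ in the same rectangle.

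\begin{lem}\label{lem:compare}
If $W_t$ is admissible, then $M(W_t)\supseteq W_t$. If in addition no neighborhood $N(x)$ with $x\in R$ contains two sites of $\bar Q_t$, then $F_t(W_t)\supseteq W_{t+1}$.
\end{lem}

\subsection{Pairs of Errors and Growth}

Set $L=10K$ and consider the localized process
\begin{equation}\label{eq:local}
D_{t+1}=F_t(D_t)\cap B_{7L},\qquad t\ge0.
\end{equation}
It uses only the reference errors in $\Lambda=B_{7L+1}$. Call $t$ a \emph{burst} if, at time $t$, two sites of $\Lambda$ within distance $2$ of each other carry reference errors of either type. The probability $\kappa$ that a given time is a burst satisfies
\begin{equation}\label{eq:burst}
\eps^2\le\kappa\le CL^2\eps^2,\qquad\kappa\tau\le Ch^6\lambda^3.
\end{equation}
Consecutive bursts are therefore usually separated by more than the repair time.

Let $R_0=B_L$. Obtain $R_1,R_2,\dots,R_{24L}=B_{7L}$ by adding one line of sites at a time, on the right, top, left and bottom in cyclic order. The two side lengths of each $R_j$ differ by at most one. Let $R_j^\circ$ be $R_j$ with $\Delta_K$ removed at each corner.

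A \emph{cycle} consists of waiting for a burst and then allowing $\tau$ steps for repair. If $\sigma\ge0$ is the first burst, the first cycle ends at $\rho=\sigma+1+\tau$.

\begin{lem}[One cycle]\label{lem:cycle}
There are events $E_j$ for $0\le j\le24L$ and $E_j^+$ for $0\le j<24L$, determined by the reference errors before time $\rho$, such that
\[
\P(E_j)\ge1-Ch^6\lambda^4,\qquad\P(E_j^+)\ge ch^3\lambda^{-2},
\]
and the following hold whenever $D_0\supseteq R_j^\circ$.
\begin{enumerate}
\item[(i)] On $E_j$, we have $D_\rho\supseteq R_j^\circ$. If $j=24L$, then also $D_t\supseteq B_{3L}$ for all $t\le\rho$.
\item[(ii)] On $E_j^+$, we have $D_\rho\supseteq R_{j+1}^\circ$.
\end{enumerate}
\end{lem}

When a burst dents a side, we discard a whole triangle reaching from the nearest corner to the dent. About half of the side remains, which is enough for Lemma \ref{lem:corner} to restore the droplet. When a burst attaches two ones to the middle of a side, we view the rest of the new row as damage to the corners of a larger rectangle. That damage is repaired with probability at least a constant times $h$.

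\begin{prop}[Droplet growth]\label{prop:growth}
Let $T=\lceil h^{-5}/\kappa\rceil$ and $D_0=B_L$. The event
\[
G=\{D_t\supseteq B_{3L}\text{ for all }T\le t\le2T\}
\]
has probability at least $1-Ch^{1/2}$.
\end{prop}

Proposition \ref{prop:main} follows by applying this estimate on a grid of space-time blocks. A disagreement between the extremal trajectories can be traced back to time zero along a path that avoids the sets $A_t$. The growing droplets make such a path exponentially unlikely.

\section{Robustness and Finite Systems}\label{sec:robust}

\subsection{Variable Error Probabilities}

The values of $p$ and $q$ enter the proof only through Lemma \ref{lem:reference}. The noise therefore need not be homogeneous.

\begin{cor}\label{cor:variable}
Let $p>q$ satisfy the assumptions of Proposition \ref{prop:main}. Then \eqref{eq:couple} holds for independent errors with any probabilities $p_{x,t}\ge p$ and $q_{x,t}\le q$ such that $p_{x,t}+q_{x,t}\le1$.
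\end{cor}

\subsection{Memory on a Torus}

On an $n\times n$ torus with $n$ fixed and $p=q\to0$, \citet{bbjw} show that passing between the two constant configurations takes time of order $p^{-(n+1)}$. At fixed biased noise, enlarging the torus adds very little storage time.

\begin{cor}\label{cor:torus}
Under the assumptions of Proposition \ref{prop:main}, the total variation mixing time on the $n\times n$ torus is $O(\log n)$, with a constant depending on $p$ and $q$.
\end{cor}

\section{Conclusion and Open Questions}\label{sec:conclusion}

For every fixed nonzero bias, synchronous majority voting on the square lattice forgets its initial state once the noise is small enough. Single errors keep the corners of a favored droplet in repair, and pairs of errors enlarge it.

Our result does not cover the cusp $|p-q|\le m^{11/10}$ or intermediate noise levels. The exponent $11/10$ has not been optimized. The method cannot reach the diagonal, however, because it requires repair to finish between bursts, and the repair time diverges as the bias vanishes at fixed noise. We also leave open the corresponding statements for continuous-time updating and for higher dimensions, where we have no analogue of \eqref{eq:drift}.

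\appendix
\numberwithin{equation}{section}

\section{Proofs for Growing Droplets}

\subsection{Proof of Lemma \ref{lem:reference}}

Choose $\eta>0$ with $\bar p+\eta\le p$ and $(1-\eta)\eps\ge q$, and sample the sets $S_t$ independently of the reference errors. Give a space-time point the mark $1$ if it lies in $\bar P_t\cup S_t$, the mark $-1$ if it lies in $\bar Q_t\setminus S_t$, and the mark $0$ otherwise. The mark equals $1$ with probability at most $p$ and equals $-1$ with probability at least $q$. It is thus stochastically smaller than the corresponding mark for $(P_t,Q_t)$.

Coupling the marks independently at each point gives $P_t\supseteq\bar P_t\cup S_t$ and $Q_t\subseteq\bar Q_t\setminus S_t$. Hence
\[
\underline\xi_t\supseteq\big((A_t\cup\bar P_t)\setminus\bar Q_t\big)\cup S_t.
\]
Applying $M$ proves \eqref{eq:reference}. \qed

\subsection{Proof of Lemma \ref{lem:corner}}

For every diagram $Y$ and every $x\in\N^2$,
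\begin{multline*}
\mathbf 1_Y(x)-\mathbf 1_Y(x-e_1)-\mathbf 1_Y(x-e_2)+\mathbf 1_Y(x-e_1-e_2)\\
=\mathbf 1\{x=0\}-\mathbf 1\{x\text{ addable}\}+\mathbf 1\{x-e_1-e_2\text{ removable}\}.
\end{multline*}
Off the axes, this is checked on the six downward closed subsets of a $2\times2$ square. On the axes, at most two terms on the left can be nonzero and the identity is immediate. Multiplying by $\theta^{|x|}$ and summing gives
\[
(\theta-1)^2\Phi(Y)=1-\sum_{x\text{ addable}}\theta^{|x|}+\theta^2\sum_{y\text{ removable}}\theta^{|y|}.
\]
Since $\alpha=\beta\theta^2$, the expected increment of $\Phi$, given all earlier errors, is
\[
\beta\sum_{x\text{ addable}}\theta^{|x|}-\alpha\sum_{y\text{ removable}}\theta^{|y|}=\beta-\gamma\Phi(Y).
\]
Only linearity of expectation is used, so correlations between simultaneous flips play no role. This proves \eqref{eq:drift}.

If $Y_0\subseteq\Delta_a$, iteration yields
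\[
\E\,\Phi(Y_t)\le e^{-\gamma t}a^2\theta^a+(\theta-1)^{-2}.
\]
A diagram not contained in $\Delta_b$ has $\Phi\ge\theta^b$. Moreover, $a^2+(\theta-1)^{-2}\le C\lambda^2h^{-2}\le\eps^{-1}$. Markov's inequality gives
\[
\P(Y_t\not\subseteq\Delta_{a+K})\le\theta^{-K}\eps^{-1}\le\eps^9
\]
for every $t$. Since $e^{-\gamma\tau}\theta^a\le1$, it also gives $\P(Y_\tau\not\subseteq\Delta_K)\le\eps^9$. A union bound proves \eqref{eq:repair}. \qed

\subsection{Proof of Lemma \ref{lem:compare}}

Cut $R$ into four parts, between the two full rows and between the two full columns. Each diagram avoids these rows and columns, so it lies in the part containing its corner. Fix one part, with diagram $Y$, and use its coordinates.

Let $x\in W_t$ lie in this part. For $i=1,2$, the site $x+e_i$ either lies in the same part and outside $Y$, or lies in one of the full rows or columns. Thus $x$, $x+e_1$ and $x+e_2$ belong to $W_t$, which proves $M(W_t)\supseteq W_t$.

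Now assume the condition on $\bar Q_t$, and let $x\in W_{t+1}$ lie in this part. There are three cases.
\begin{itemize}
\item If $x\in W_t$ is not addable, then $x-e_1$ or $x-e_2$ also belongs to $W_t$. So $N(x)$ contains at least four sites of $W_t$, of which at most one is in $\bar Q_t$.
\item If $x\in W_t$ is addable, then it was not added. So none of $x$, $x+e_1$, $x+e_2$ is in $\bar Q_t$.
\item If $x\notin W_t$, then $x$ was removed from $Y$. The sites $x+e_1$ and $x+e_2$ belong to $W_t$, one of the other three sites of $N(x)$ belongs to $\bar P_t$, and $N(x)$ avoids $\bar Q_t$.
\end{itemize}
In each case $N(x)$ contains at least three sites of $(W_t\cup\bar P_t)\setminus\bar Q_t$, so $x\in F_t(W_t)$. \qed

\subsection{Proof of Lemma \ref{lem:cycle}}

We use Lemma \ref{lem:compare} in the following form. For a rectangle inside $B_{7L}$, the inclusion $D_t\supseteq W_t$ passes from $t$ to $t+1$ whenever $W_t$ is admissible and $t$ is not a burst.

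The errors at time $\sigma$ have the law of one time step conditioned to be a burst. They are independent of $\sigma$ and of the earlier errors. The errors after time $\sigma$ are independent of all these and have their original law.

Write $R=R_j$, and let $n$ be the number of sites on its shorter side. Then $20K+1\le n\le140K+1$, and the longer side has at most $n+1$ sites.

\medskip
\noindent\underline{Step 1: before the burst}. Start the four corner chains from $\Delta_K$. Let $H$ be the event that all four stay in $\Delta_{2K}$ up to and including time $\sigma$. It is determined by $\sigma$ and the errors before time $\sigma$. By \eqref{eq:burst}, $\P(\sigma>\eps^{-3})\le e^{-1/\eps}$. Lemma \ref{lem:corner} therefore gives $\P(H)\ge1-C\eps^6$. On $H$, the droplets $W_t$ are admissible and $D_t\supseteq W_t$ for all $t\le\sigma$.

\medskip
\noindent\underline{Step 2: the burst}. The probability that a given time is a burst with at least three errors in $\Lambda$ is at most $CL^4\eps^3$. Dividing by $\kappa\ge\eps^2$, we see that there are exactly two errors in $\Lambda$ at time $\sigma$, except with probability at most $CL^4\eps\le Ch^6\lambda^4$.

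Suppose that this is the case and that $H$ holds. Call a site \emph{lost} if it lies in $W_\sigma\setminus F_\sigma(W_\sigma)$. A lost site has an error in its neighborhood, because $M(W_\sigma)\supseteq W_\sigma$. Any two lost sites are therefore within distance $4$. A site whose whole neighborhood lies in $W_\sigma$ keeps at least three votes and is not lost. So each lost site is adjacent to a diagram or lies on a side of $R$.

Sites of the first kind belong to a corner triangle $\Delta_{2K+1}$. A site on a side is within distance $\lfloor n/2\rfloor$ of a corner. Hence all lost sites of the second kind belong to a single corner triangle $\Delta_b$, where $b=\lfloor n/2\rfloor+5\le100K$. It follows that $D_{\sigma+1}$ contains a droplet in $R$ with one diagram equal to $\Delta_b$ and three equal to $\Delta_{2K+1}$.

\medskip
\noindent\underline{Step 3: repair}. Restart the corner chains from these diagrams at time $\sigma+1$. Let $E_j$ be the event that $H$ holds, the burst has exactly two errors in $\Lambda$, there is no burst in $[\sigma+1,\rho)$, and the four restarted chains satisfy \eqref{eq:repair}. By the preceding steps and \eqref{eq:burst},
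\[
\P(E_j^c)\le C\eps^6+Ch^6\lambda^4+\kappa\tau\le Ch^6\lambda^4.
\]
On $E_j$, one diagram stays in $\Delta_{b+K}$ and the others stay in $\Delta_{3K+1}$. Since
\begin{equation}\label{eq:room}
(b+K)+(3K+1)\le n-2,
\end{equation}
the droplet remains admissible. At time $\rho$ all four diagrams lie in $\Delta_K$, so $D_\rho\supseteq R^\circ_j$.

If $R=B_{7L}$, then every site of $B_{3L}$ is at distance at least $8L$ from each corner, whereas $b+K=7L+K+5\le8L$. None of the diagrams used during the cycle meets $B_{3L}$. This proves (i).

\medskip
\noindent\underline{Step 4: a new row}. Let $j<24L$. After a rotation, $R_{j+1}\setminus R$ is a row of $\ell\in\{n,n+1\}$ sites. Fix two adjacent sites in its middle, leaving $a=\lfloor(\ell-2)/2\rfloor$ sites on one side and $a'=\ell-2-a$ on the other. Both $a$ and $a'$ lie in $[9K,n/2]$.

Let $H'$ be the event that, at time $\sigma$, these two sites belong to $\bar P_\sigma$ and there is no other error in $\Lambda$. It is independent of $H$, and
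\[
\P(H')=\kappa^{-1}\bar p^{\,2}(1-\bar p-\eps)^{\#\Lambda-2}\ge cL^{-2}.
\]
On $H\cap H'$, each of the two sites receives votes from itself, from the other one, and from its neighbor in $W_\sigma$. No site of $W_\sigma$ is lost. Hence $D_{\sigma+1}$ contains the droplet in $R_{j+1}$ whose diagrams at the two ends of the new row are
\[
Y_0=\Delta_{2K+1}\cup\{(i,0):0\le i<a\},\qquad Y'_0=\Delta_{2K+1}\cup\{(i,0):0\le i<a'\},
\]
and whose other two diagrams are $\Delta_{2K+1}$. Note that $Y_0\subseteq\Delta_a$ and $Y_0'\subseteq\Delta_{a'}$.

Run the corner chains of this droplet, counting time from $\sigma+1$. Let $a_t$ and $a'_t$ be the lengths of the first rows of $Y_t$ and $Y'_t$. Put $\Psi=1+(\theta-1)\Phi$ and
\[
X_t=\theta^{-a}\Psi(Y_t)+\theta^{-a'}\Psi(Y'_t).
\]
Summing over the first row gives $\Psi(Y_t)\ge\theta^{a_t}$, and likewise for $Y'_t$. By the arithmetic-geometric mean inequality,
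\[
a_t+a'_t\ge\ell-1\quad\Longrightarrow\quad X_t\ge2\sqrt\theta.
\]
Initially, $X_0\le2+2(2K+1)^2\theta^{-7K}\le2+\eps^9$. By \eqref{eq:drift}, the conditional expected increment of $X_t$ is at most $2\eps^{10}$. Thus $X_t+2\eps^{10}(\tau-t)$ is a nonnegative supermartingale for $0\le t\le\tau$, with initial value at most $2+\eps^6$. The maximal inequality gives
\begin{equation}\label{eq:survive}
\P\big(a_t+a'_t\le\ell-2\text{ for all }t\le\tau\big)\ge1-\frac{2+\eps^6}{2\sqrt\theta}=\frac h4+O(h^2).
\end{equation}

Let $E_j^+$ be the event that $H\cap H'$ holds, the event in \eqref{eq:survive} occurs, there is no burst in $[\sigma+1,\rho)$, and these four chains satisfy \eqref{eq:repair}. Then
\[
\P(E_j^+)\ge cL^{-2}\Big(\frac h4-Ch^2-\kappa\tau-C\eps^6\Big)\ge ch^3\lambda^{-2}.
\]
On $E_j^+$, the droplet keeps two adjacent full rows by \eqref{eq:room}, because both large diagrams are attached to the same side. The columns met by the diagrams lie at the two ends, and their number is at most
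\[
\max(a_t,3K+1)+\max(a'_t,3K+1)\le\ell-2.
\]
Here we used $a_t+a'_t\le\ell-2$, the bounds $a_t,a'_t\le b+K$, and \eqref{eq:room}. The droplet therefore remains admissible, and $D_\rho\supseteq R_{j+1}^\circ$. This proves (ii). \qed

\subsection{Proof of Proposition \ref{prop:growth}}

Let $0=\rho_0<\rho_1<\cdots$ be the starting times of successive cycles. Set $j_0=0$. Put $j_{i+1}=j_i+1$ if $j_i<24L$ and $E^+_{j_i}$ occurs for the errors shifted by $\rho_i$. Otherwise put $j_{i+1}=j_i$. Say that cycle $i$ \emph{fails} if the shifted event $E_{j_i}$ does not occur. By Lemma \ref{lem:cycle}, $D_{\rho_i}\supseteq R^\circ_{j_i}$ as long as no earlier cycle has failed.

Each $\rho_i$ is a stopping time, so the probability bounds of Lemma \ref{lem:cycle} hold conditionally on the earlier cycles. Let $J=\lceil h^{-9/2}\rceil$, and let $g=ch^3\lambda^{-2}$ be the lower bound on the growth probability. We exclude three events.

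First, $Jg\ge48L$ for small $\eps$. Comparison with a binomial variable and Chebyshev's inequality give
\[
\P(j_J<24L)\le\P\big(\mathrm{Bin}(J,g)<24L\big)\le\frac4{Jg}\le h.
\]

Second, a cycle has mean length $\kappa^{-1}+\tau\le2/\kappa$. Hence $\P(\rho_J>T)\le2J/(\kappa T)\le Ch^{1/2}$.

Third, every completed cycle contains a burst. The expected number of cycles that start by time $2T$ is thus at most $1+2T\kappa\le Ch^{-5}$. The probability that one of them fails is at most $Ch^{-5}\cdot h^6\lambda^4\le Ch^{1/2}$.

Outside these events, each $t\in[T,2T]$ lies in a cycle $i\ge J$ that does not fail and starts with $D_{\rho_i}\supseteq R^\circ_{24L}$. Lemma \ref{lem:cycle}(i) gives $D_t\supseteq B_{3L}$. \qed

\section{Proofs of Ergodicity}

\subsection{A Contour Estimate}

A \emph{block} is a point $(z,k)\in\Z^2\times\Z$, and $k$ is its \emph{level}. Two blocks are adjacent if their $\ell^\infty$ distance is one. The nine \emph{predecessors} of $(z,k)$ are its neighbors at level $k-1$.

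Call $(z,k)$ \emph{good} if, for every predecessor $(z',k-1)$, the translate of $G$ by the space-time vector $(2Lz',(k-1)T)$ occurs. Otherwise call it \emph{bad}. By Proposition \ref{prop:growth}, a block is bad with probability $\delta\le Ch^{1/2}$. Its status depends only on the reference errors in
\[
(2Lz+B_{9L+1})\times[(k-1)T,(k+1)T).
\]
The blocks in any one coset of $10\Z^3$ therefore have independent statuses.

A \emph{trap} is a finite connected set of blocks that contains all the predecessors of each of its good blocks.

\begin{lem}\label{lem:trap}
There is $\zeta\le\min(C\eps^c,1/2)$ such that, for every block $v$ and every $n\ge1$, the probability that $v$ belongs to a trap meeting at least $n$ levels is at most $2\zeta^n$.
\end{lem}

\begin{proof}
We use the following theorem of \citet{bb}; see also \citet{timar}. In a Cayley graph of a finitely presented group with one end, the number of minimal edge cutsets of size $b$ separating a given vertex from infinity is at most $C_0^b$, where $C_0$ depends only on the graph. The block graph is a Cayley graph of $\Z^3$. So at most $C_0^b$ finite connected sets contain $v$, have connected complement, and have $b$ boundary edges.

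Let $U\ni v$ be a trap meeting at least $n$ levels. Let $\widehat U$ be the union of $U$ and the finite components of its complement. Then $\widehat U$ is a set of the kind just counted. Its number $b$ of boundary edges is at least $n$, because every level it meets contains a horizontal boundary edge.

The endpoints of a horizontal boundary edge have a common predecessor. One of the two edges leading to that predecessor is a boundary edge. Each nonhorizontal edge arises in this way from at most eight horizontal edges, so at least $b/9$ boundary edges are nonhorizontal.

Along any lattice line in a predecessor direction, one enters the finite set $\widehat U$ as often as one leaves it. Hence half of the nonhorizontal boundary edges lead from a block in $\widehat U$ to a predecessor outside $\widehat U$. Such a block is adjacent to the infinite component of the complement of $U$, so it belongs to $U$. Since $U$ is a trap, the block is bad.

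Each block has nine predecessors, so $\widehat U$ determines at least $b/162$ blocks that must be bad. At least a thousandth of them lie in one coset of $10\Z^3$. The probability in question is thus at most $\sum_{b\ge n}\zeta^b$ with $\zeta=C_0\delta^{1/162000}$. For small $\eps$, we have $\zeta\le1/2$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:main}}

Assume $p>q$. By \eqref{eq:bias}, every $\eps>q$ sufficiently close to $q$ satisfies $\eps<\eps_0$ and $\bar p=\eps+\eps^{11/10}<p$. Fix such an $\eps$ and use the coupling of Lemma \ref{lem:reference}.

\medskip
\noindent\underline{Step 1: occupied blocks}. For $k\ge1$, call the block $(z,k)$
\begin{itemize}
\item \emph{occupied} if $A_t\supseteq2Lz+B_L$ for all $kT\le t\le(k+1)T$;
\item \emph{seeded} if $S_{kT-1}\supseteq2Lz+B_{L+1}$;
\item \emph{rooted} if a path of good blocks leads from it to level $1$, each step going to a predecessor.
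\end{itemize}
If $(z,k)$ is occupied or seeded, then $A_{kT}\supseteq2Lz+B_L$. By \eqref{eq:reference}, $A_t$ then contains the corresponding translate of the process \eqref{eq:local} at all later times. Since $2Lz+B_{3L}$ contains $2Lz'+B_L$ whenever $\|z'-z\|_\infty\le1$, a good block with an occupied or seeded predecessor is occupied.

Given a rooted block at level $k$, choose a path to level $1$ as a function of the reference errors. Conditionally on those errors, its blocks at levels $1,\dots,k-1$ are seeded independently, each with probability $s=\eta^{(2L+3)^2}>0$. If one is seeded, every block above it on the path is occupied. Therefore
\begin{equation}\label{eq:rooted}
\P\big((z,k)\text{ is rooted and not occupied}\big)\le(1-s)^{k-1}.
\end{equation}

A block at a positive level that is not rooted belongs to a trap. To see this, take all blocks reachable from it by predecessor paths in which every block except possibly the last is good. These paths cannot pass below level $1$, so the resulting set is finite. It is connected and contains the predecessors of its good blocks.

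\medskip
\noindent\underline{Step 2: disagreement paths}. Suppose that $x\in\overline\xi_t\setminus\underline\xi_t$ with $t\ge1$. The two votes at $x$ must differ. Hence $x\notin A_t$, and the two trajectories disagree at some site of $N(x)$ at time $t-1$. Iterating gives sites $x_t=x,x_{t-1},\dots,x_0$ such that
\[
|x_u-x_{u-1}|\le1\quad\text{and}\quad x_u\notin A_u\qquad\text{for }1\le u\le t.
\]

Let $t\ge2T$ and $n=\lfloor t/(2T)\rfloor$. For $nT\le u\le t$, assign to $(x_u,u)$ the block $(z,\lfloor u/T\rfloor)$ with $x_u\in2Lz+[-L,L)^2$. These blocks are unoccupied, have level at least $n$, and form a connected set meeting at least $n$ levels. They lie in a deterministic collection of at most $Ct^3$ blocks.

If none of them is rooted, each lies in a trap. The union of these traps is a trap that contains the block of $(x,t)$ and meets at least $n$ levels. Lemma \ref{lem:trap} and \eqref{eq:rooted} now give
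\[
\P\big(x\in\overline\xi_t\setminus\underline\xi_t\big)\le2\zeta^n+Ct^3(1-s)^{n-1}.
\]
This proves \eqref{eq:couple}, and hence exponential ergodicity.

\medskip
\noindent\underline{Step 3: the stationary density}. If $x\notin\underline\xi_t$, then either $x\in Q_t$ or the block of $(x,t)$ is unoccupied. Apply \eqref{eq:rooted} and Lemma \ref{lem:trap} with $n=1$, and let $t\to\infty$. This gives
\[
\mu(x\notin\xi)\le q+2\zeta\le C\eps^c.
\]
The law $\mu$ does not depend on $\eps$, so we may let $\eps\downarrow q=m$. \qed

\subsection{Proofs of Corollaries \ref{cor:ray}--\ref{cor:torus}}

For Corollary \ref{cor:ray}, take $p_r=\min\{\eps_0,(1-r)^{10},1/2\}$. Then $p-q\ge(1-r)p>p^{11/10}\ge q^{11/10}$, so Proposition \ref{prop:main} applies. Its density bound gives the weak convergence.

For Corollary \ref{cor:variable}, the comparison of marks in Lemma \ref{lem:reference} holds at every space-time point with the same $\eps$ and $\eta$. The proof of \eqref{eq:couple} is otherwise unchanged.

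For Corollary \ref{cor:torus}, the state of a site at time $t$ depends only on initial states and errors within distance $t$. If $n>2t+1$, the disagreement probability on the torus therefore equals the one on $\Z^2$. All trajectories on the torus then coincide at time $t$, except with probability at most $C_1n^2e^{-c_1t}$. For large $n$, the choice $t=\lceil3c_1^{-1}\log n\rceil$ satisfies $n>2t+1$ and makes this probability at most $C_1/n$. \qed

\end{document}
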